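# Linear Sketches Are Universal: Three-Party Protocols and Multi-Pass Streams

Claude

*Autonomous unpublished manuscript*

## Abstract

Dimensionality reduction for streaming and distributed problems is almost always done with linear maps. Existing proofs that linearity is without loss of generality for randomized algorithms need the input to be split into a number of pieces that grows with its dimension. We give two reductions which remove this requirement.

1. Three parties hold $x_1,x_2,x_3\in\mathbb F_2^n$ and solve an arbitrary problem about $z=x_1+x_2+x_3$, using $s$ bits of randomized communication and any number of rounds. We show that $\mathrm{poly}(s)$ adaptive linear measurements of $z$ solve the same problem. This is a lifting theorem from randomized parity decision trees to three-party communication, valid for all partial functions and relations.
2. We convert any $p$-pass, $s$-bit turnstile algorithm into a $p$-round linear sketch, over the integers, the reals, or modulo $N$. If the algorithm handles $2p+1$ updates per coordinate, the sketch takes $\mathrm{poly}(ps)$ measurements per round. If it handles $O(p^2s)$ updates per coordinate, the sketch takes $O(ps)$ measurements per round.

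It follows that every turnstile algorithm for a norm yields a real linear dimensionality reduction for that norm. We also deduce that finding an approximate top singular pair of an $n\times n$ matrix in $n^{2-\Omega(1)}$ bits requires $\Omega(\log n)$ passes, which matches the power method.

## 1 Introduction

A linear sketch replaces a vector $z$ by a short vector $Sz$, where the random matrix $S$ does not depend on $z$. Such a summary can be maintained under updates and added across servers. Li, Woodruff and Yasuda [LWY21] restrict their study of $\ell_1$ dimensionality reduction to linear maps for this reason, as does most work on norms, regression and distances between distributions.

This work asks how much the restriction can cost. If $z$ is only available as a sum of a few vectors, can nonlinear messages about the summands do much better than linear measurements of $z$? The question has been studied in two settings.

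**Distributed Protocols.** Suppose that $k$ parties hold vectors in $\mathbb F_2^n$ and wish to compute $f(x_1+\dots+x_k)$. They can run an adaptive linear sketch for $f$, also called a *parity decision tree*, at a cost of $k$ bits per measurement. For deterministic protocols and total Boolean functions this is optimal up to a polynomial. Yao [Yao16] proved this for four parties, and Hatami, Hosseini and Lovett [HHL18] for two.

Much less is known for randomized protocols, which are the ones that matter for sketching. Kannan, Mossel, Sanyal and Yaroslavtsev [KMSY18] conjectured that linear sketches are essentially optimal among two-party one-way protocols. Hosseini, Lovett and Yaroslavtsev [HLY19] proved such a statement for one-way protocols with $\Omega(n)$ parties. We know of no general polynomial simulation for a constant number of parties.

**Data Streams.** In a turnstile stream, $z$ is the sum of a sequence of updates. Following Ganguly's work on deterministic algorithms [Gan08], Li, Nguyen and Woodruff [LNW14] showed that one-pass algorithms can be made linear. Ai, Hu, Li and Woodruff [AHLW16] extended this to several passes. Both reductions assume correctness on streams of superexponential length. Polynomial length suffices for one pass, by [HLY19] for modular updates and by Jiang, Liu and Yu [JLY26] for integer updates. Some assumption is needed, since Kallaugher and Price [KP20] separate streaming from sketching when the stream is very short or its intermediate values are tightly bounded.

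### 1.1 Our Results

**Distributed Protocols:** Each party sees its own input and the public coins, and writes on a shared blackboard. The output is determined by the blackboard and the coins.

**Theorem 1.1.** *Let $\Pi$ be a randomized three-party protocol on $\mathbb F_2^n$ that communicates $s\ge1$ bits, and let $\delta\in(0,1/2)$. There is a randomized parity decision tree of depth $(s/\delta)^{O(1)}$ with the following property. For every $z$, its output is within total variation distance $\delta$ of the output of $\Pi$ on a uniformly random triple with sum $z$.*

So a protocol solving any relation of $x_1+x_2+x_3$ with error $\delta_0$ gives a tree with error $\delta_0+\delta$. The depth does not depend on $n$. In particular, randomized three-party communication and randomized parity decision tree depth are polynomially related for every partial Boolean function. The two-party case is not settled here.

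**Data Streams:** Let $G$ be $\mathbb Z^n$, $\mathbb R^n$ or $(\mathbb Z/N\mathbb Z)^n$. Write $|x|$ for the Euclidean norm, with the convention $|x|=0$ in the modular case. A *measurement* is specified by $a\in\mathbb Z^n$. It returns $a\cdot z$ if $G=\mathbb R^n$, and $a\cdot z \bmod N$ otherwise. A *$p$-round sketch* chooses each round of measurements from its random coins and the earlier answers. For $p=1$ it is an oblivious linear map.

A *batch* is a vector of $G$, presented as one update per coordinate. We only assume that an algorithm carries at most $s$ bits from one batch to the next. Its random coins are free, and its output may have any length.

**Theorem 1.2.** *Let $\mathcal A$ be a randomized $p$-pass, $s$-bit algorithm. Let $M\ge1$, $\delta\in(0,1/2)$ and $d=\Theta(ps+\log(p/\delta))$. There is $N_0=M(2nsp/\delta)^{O(p)}$ such that the following holds for either choice of parameters:*

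* *(a) $b=O(pd)$ and $r=O(d)$;*
* *(b) $b=2p+1$ and $r=O(d^4p^2/\delta^2)$.*

*There is a $p$-round sketch with $r$ measurements per round such that, for every $|z|\le M$, its output is within total variation distance $\delta$ of the output of $\mathcal A$ on a random stream with sum $z$. The stream has $b$ batches, each of norm at most $N_0$. When $G=\mathbb Z^n$, the modulus may be any $N\ge N_0$.*

For one pass, three updates per coordinate therefore force linearity. Over $\mathbb F_2$, part (a) gives the $O(s)$ dimension of [HLY19] with $O(s)$ parties in place of $\Omega(n)$. For any constant number of passes and polynomial $M$, the integer streams have polynomial length even when written with unit updates. Both theorems are information-theoretic, and we do not bound the time or randomness used by the sketch.

**Corollary 1.3.** *Let $\|\cdot\|$ be a norm on $\mathbb R^n$ within a factor $n^{O(1)}$ of the Euclidean norm. Suppose that a $p$-pass, $s$-bit algorithm gives a $\Delta$-approximation to $\|z\|$ with probability $0.9$, on integer streams with updates of size $(2nsp/\varepsilon)^{O(p)}$. Then a $p$-round real sketch with $O(ps)$ measurements per round gives a $(1+O(\varepsilon))\Delta$-approximation with probability $0.8$, for every $z\in\mathbb R^n$.*

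By John's theorem, every norm satisfies the hypothesis in a suitable basis. Lower bounds for real sketches thus become multi-pass bit lower bounds. The same argument applies to search problems, and we give one example.

**Corollary 1.4.** *Fix $\beta>0$. Consider turnstile streams with $O(\log^2 n)$-bit updates to an $n\times n$ matrix $A$. An algorithm that uses $n^{2-\beta}$ bits and, with probability $0.9$, outputs unit vectors $a,b$ with $a^\top Ab\ge\|A\|_{\rm op}/2$ must make $\Omega(\log n)$ passes.*

The power method solves this problem in $O(\log n)$ passes and $\tilde O(n)$ bits.

### 1.2 Our Techniques

A short message confines its sender to a dense set. The sum of two dense sets resembles a mixture of uniform distributions on cosets of large subgroups. Adding a uniform element of a subgroup $V$ to $z$ hides everything except $z+V$, which is a linear sketch. The difficulty is that the parties who do the hiding speak again later.

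**Ingredient 1: One Regular Party.** Call a set *regular* if adding two other dense sets to it never produces a point much more often than a random set would. A single regular party bounds from above the probability of anything the other two say. Since probabilities sum to one, upper bounds are enough for a simulation. After a party speaks, we cut its set into regular pieces, each inside its own coset, and this party takes over the role.

**Ingredient 2: Cosets That Do Not Pile Up.** The pieces are disjoint, but their cosets may overlap heavily on a tiny set, and this would invalidate the handover. We prove a density increment that steers away from any prescribed tiny set (Lemma 3.2). It gives a partition whose cosets are well dispersed (Lemma 3.3). The loss in dispersion depends only on the *denser* of the two sets that witness irregularity. This asymmetry lets us use the same parameters in every round.

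**Ingredient 3: Eliminating One Block per Pass.** For streams we split $z$ into blocks of Gaussian shares with increasing widths. In each pass one block hides $z$ from the rest of the stream, which can then be sampled from a sketch. That block is not used for hiding again. A direct Fourier estimate would need widths exponential in $s$. We avoid this by applying Markov's inequality for polynomials along the direction of the shift.

### 1.3 Additional Related Work

Theorem 1.1 uses the theorem of Kelley and Meka [KM23] as a black box. Restoring pseudorandomness after each message follows the lifting strategy of Göös, Pitassi and Watson [GPW17]. Partitions like that of Lemma 3.1 appear in work on corners [JLLOS25].

The use of Chang's lemma [Cha02] to extract a sketch is from [HLY19], and the integer reduction of [JLY26] is also Fourier-analytic. Lemma 4.2 adapts to Gaussian weights the almost-periodicity arguments of Croot and Sisask [CS10], Sanders [San12], and Schoen and Sisask [SS16]. The sketching lower bound inside Corollary 1.4 follows the method of [SER18, KW23]. Our contribution there is its transfer to general algorithms.

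## 2 Preliminaries

We write $\kappa$ for a sufficiently large absolute constant, which may differ between definitions. Total variation distance is denoted $\mathrm{TV}$. Both reductions are carried out separately for each value of the random coins, so we assume that $\Pi$ and $\mathcal A$ are deterministic.

### 2.1 Dense sets over $\mathbb F_2$

If $A$ lies in a coset of a subspace $V$, its *density* there is $|A|/|V|$. The set is *$(r,\tau)$-spread* if passing to a subcoset of codimension at most $r$ never increases its density by a factor above $1+\tau$.

For $A,E$ in cosets of $V$, let $\varphi_{A,E}$ be the probability density of $x+y$ for independent uniform $x\in A$ and $y\in E$. Densities and $L_m$ norms are taken with respect to the uniform distribution on the coset containing $A+E$. Note that $\varphi_{A,E}\le|V|/|A|$.

**Theorem 2.1** (Near-uniformity from spreadness, [KM23]; see also [BS23]). *Let $m\ge1$ and $\zeta\in(0,1)$. If $A$ and $E$ have density at least $2^{-m}$ and are $((\kappa m/\zeta)^\kappa,\zeta/\kappa)$-spread, then $\|\varphi_{A,E}-1\|_m\le\zeta$.*

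### 2.2 Gaussians on cosets

Let $\Lambda\subseteq G$ be the common kernel of some measurements. It carries counting measure, or Lebesgue measure when $G=\mathbb R^n$. For a coset $K$ of $\Lambda$, let $\gamma_{K,R}$ be the distribution on $K$ with density $g(x)\propto e^{-\pi|x|^2/R^2}$. In the modular case it is uniform.

Put $e(t)=e^{2\pi it}$, and let $\|t\|_{\mathbb T}$ be the distance from $t$ to $\mathbb Z$. Every character of $\Lambda$ has the form $e(\theta\cdot x)$ with $\theta\in\mathbb R^n$. In the modular case we only use $\theta\in N^{-1}\mathbb Z^n$.

**Lemma 2.2.** *Let $x\in K$ and $v\in\Lambda$.*

1. *If $|x|\le\sqrt nR$ and $|v|\le\zeta R/(10\sqrt n)$ with $\zeta\le1$, then $e^{-\zeta}\le g(x+v)/g(x)\le e^\zeta$.*
2. *If $|v|\le R/\sigma$ with $\sigma\ge2$, then $|\mathbb E_{t\sim\gamma_{K,R}}\,e(\theta\cdot t)|\le3\exp(-\pi\sigma^2\|\theta\cdot v\|_{\mathbb T}^2)$.*
3. *If $t\sim\gamma_{\Lambda,R}$, then $\mathbb E|t|^2\le nR^2/(2\pi)$ and $\mathrm{TV}(t,t+v)\le2|v|/R$.*

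The proof is deferred to Appendix A.

**Definition 2.3.** A random vector is *$(R,d)$-dense* over $\Lambda$ if its norm is always at most $\sqrt nR$ and its law is at most $2^d\gamma_{K,R}$ for some coset $K$ of $\Lambda$.

## 3 Linearizing Three-Party Protocols

In this section we prove Theorem 1.1. We first collect the parameters:
$$\varepsilon=\frac{\delta}{\kappa s},\qquad d=\lceil(4s+2)\log_2(1/\varepsilon)\rceil,\qquad D=\lceil\kappa d^2/\varepsilon\rceil .$$
Throughout the section, "poly" means $(D/\varepsilon)^{O(1)}=(s/\delta)^{O(1)}$.

### 3.1 Flat cells

A *cell* is a product $A\times E$ together with a subspace $V$ such that $A$ and $E$ each lie in a coset of $V$. Its *volume* is $|V|^2$ and its density is $|A||E|/|V|^2$. It is *flat* if $\|\varphi_{A,E}-1\|_D\le\varepsilon/20$.

Suppose that a cell is flat and that $H$ has density $h$ in the coset containing $A+E$. Hölder's inequality gives
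$$\Big|\Pr_{x\in A,\,y\in E}[x+y\in H]-h\Big|\le\frac\varepsilon{20}h^{1-1/D}\le\frac\varepsilon{10}\max(h,2^{-D}).\tag{1}$$

**Lemma 3.1** (Flat partition). *Let $A,E$ have density at least $2^{-D}$ in cosets of $V$. All but a $2^{-D}$ fraction of $A\times E$ can be partitioned into flat cells whose subspaces have codimension poly in $V$.*

*Proof.* Put $D'=10D+8$ and $m=D'+7$. By Theorem 2.1 there are $r=\mathrm{poly}$ and $\tau=\Theta(\varepsilon)$, with $\tau\le1/10$, such that any two $(r,3\tau)$-spread sets of density at least $2^{-m}$ form a flat cell.

We use a greedy procedure with parameters $(r',\tau')$ on a set of density $\alpha\ge10\cdot2^{-m}$. While more than a tenth of the set remains, take the remainder. Restrict it repeatedly to subcosets of codimension at most $r'$ that increase its density by a factor above $1+\tau'$, and remove the resulting piece. Each piece is $(r',\tau')$-spread and has density at least $\alpha/10$ in a coset of codimension $O(r'm/\tau')$. The sizes of these cosets therefore sum to at most ten times the size of the original coset.

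Let $r_2=O(rm/\tau)$ be the codimension bound for parameters $(r,\tau)$. Refine a cell $A'\times E'$ of density at least $2^{-D'}$ in two steps.

1. Run the procedure on $A'$ with parameters $(r+r_2,\tau^2)$. For each piece $A_1$, with subspace $V_1$, split $E'$ by cosets of $V_1$.
2. On each part of $E'$ whose density is at least a tenth of that of $E'$, run the procedure with parameters $(r,\tau)$. For each piece, with subspace $V_2$, split $A_1$ by cosets of $V_2$.

All leftover products are kept as cells, with the subspace they had when they were left over. Each step multiplies the total volume by at most $11$.

Divide the densities of $A_1$ on the cosets of $V_2$ by their mean. The resulting ratios are at most $1+\tau^2$, so at most a $\tau$ fraction of them are below $1-\tau$. On each of the other cosets $A_1$ is $(r,3\tau)$-spread, because $(1+\tau^2)/(1-\tau)\le1+3\tau$. Hence flat cells cover at least a $0.9^3(1-\tau)\ge1/2$ fraction of $A'\times E'$.

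Starting from $A\times E$, refine all non-flat cells of density at least $2^{-D'}$, and do so $D+1$ times. The remaining cells of this kind cover at most a $2^{-D-1}$ fraction. The cells of density below $2^{-D'}$ contain at most
$$2^{-D'}121^{D+1}|V|^2\le2^{-3D-1}|V|^2\le2^{-D-1}|A||E|$$
points. ∎

### 3.2 Regular sets

A set $C$ in a coset of $V$ is *regular* there if
$$\#\{(x,y,w)\in A\times E\times C:\ x+y+w=z\}\le(1+\varepsilon)\frac{|A||E||C|}{|V|}\tag{2}$$
for every $z$, every $A$ of density at least $2^{-d}$ in a coset of $V$, and every $E$ of density at least $2^{-D}$ in a coset of $V$.

**Lemma 3.2** (Increment avoiding a small set). *Let $C$ have density $\alpha\ge2^{-d}$ in a coset $K$, and suppose that it is not regular. Let $T$ have density at most $\mu$ in $K$, where $\mu\ge2^{-D}$. Then on some subcoset of codimension poly, $C$ has density at least $(1+\varepsilon/4)\alpha$ and $T$ has density at most $2^{6d}\mu$.*

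*Proof.* Take $A,E$ violating (2), and translate $E$ so that $z=0$. For uniform $(x,y)\in A\times E$ we have $\Pr[x+y\in C]>(1+\varepsilon)\alpha$. Since $\varphi_{A,E}\le2^d$, we also have $\Pr[x+y\in T]\le2^d\mu$. Define
$$f=\mathbf 1_C-(1+\varepsilon/2)\alpha-\lambda\mathbf 1_T,\qquad\lambda=\frac{\varepsilon\alpha}{2^{d+2}\mu}.$$
Then $f\le1$ and $\mathbb Ef(x+y)>\varepsilon\alpha/4>2^{-D}$. By Lemma 3.1, the average of $f(x+y)$ is positive on some flat cell. On that cell,
$$\Pr[x+y\in C]\ge(1+\varepsilon/2)\alpha\qquad\text{and}\qquad\Pr[x+y\in T]\le1/\lambda .$$
Apply (1) on the coset containing the sums from this cell. The density of $C$ there is at least $(1+\varepsilon/2)\alpha/(1+\varepsilon/10)\ge(1+\varepsilon/4)\alpha$. The density of $T$ is at most $\max(2^{-D},2/\lambda)\le2^{6d}\mu$. ∎

**Lemma 3.3** (Dispersed regular partition). *Let $B$ have density $\alpha\ge2^{-d}/\varepsilon$ in a coset $K$. All but an $\varepsilon$ fraction of $B$ can be partitioned into sets $B_i$ with two properties.*

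1. *$B_i$ is regular and has density at least $\varepsilon\alpha$ in a subcoset $K_i$ of codimension poly.*
2. *Every $H\subseteq K$ of density at most $2^{-D}$ satisfies*
$$\sum_i\frac{|B_i|}{|B|}\cdot\frac{|H\cap K_i|}{|K_i|}\le3\cdot2^{-D/4}.$$

*Proof.* Suppose that $B_1,\dots,B_{i-1}$ have been chosen and more than an $\varepsilon$ fraction of $B$ remains. Define functions on $K$, and the set where they pile up, by
$$u_j=\frac{|B_j|}{|B|}\cdot\frac{|K|}{|K_j|}\mathbf 1_{K_j},\qquad T_i=\Big\{\sum_{j<i}u_j>2^{D/2}\Big\}.$$
The sum has mean at most $1$, so $T_i$ has density at most $2^{-D/2}$.

Apply Lemma 3.2 repeatedly to the remainder of $B$ and to $T_i$. After $O(d/\varepsilon)$ applications we reach a coset $K_i$ on which the remainder is regular. Let $B_i$ be the part of the remainder in $K_i$. This gives the first property. Moreover, the density of $T_i$ in $K_i$ is at most $2^{-D/2+O(d^2/\varepsilon)}\le2^{-D/4}$.

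The quantity in the second property is the mean of $\mathbf 1_H\sum_iu_i$ over $K$. We split $u_i$ according to $T_i$. The function $\sum_iu_i\mathbf 1_{T_i}$ has mean at most $2^{-D/4}$. Each $u_i$ is at most $1/\alpha\le2^d$, so the definition of $T_i$ gives $\sum_iu_i\mathbf 1_{K\setminus T_i}\le2^{D/2}+2^d$ pointwise. The total is at most $2^{-D/4}+2\cdot2^{-D/2}$. ∎

### 3.3 The simulation

A *state* consists of a node of $\Pi$, a subspace $V$ for which $z+V$ has been queried, and one set for each party. We maintain the following invariants after $t$ steps.

* Every triple in the product of the three sets reaches the node.
* The sets lie in cosets of $V$ whose sum is $z+V$, and they have density at least $\varepsilon^{2t}$.
* One party is designated *idle*, and its set is regular.

Initially $V$ and all three sets are $\mathbb F_2^n$. In each step a non-idle party is *active*. It is the next speaker if that party is not idle. Otherwise it is another party, which sends an empty message. The active party becomes idle afterwards, so there are at most $2s$ steps.

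Let $B$ be the active party's set, $C$ the idle party's set, and $A$ the third set. Write $\varphi=\varphi_{A,C}$. One step proceeds as follows.

1. Split $B$ according to the message, and discard a part of size below $\varepsilon|B|$. Apply Lemma 3.3 to each remaining part. Choose a piece $B_i$ with probability $w_i=|B_i|/|B|$, and abort with the leftover probability.
2. Let $V_i$ be the subspace parallel to $K_i$. Query $z+V_i$, and compute the mean $m_i$ of $\varphi$ on $z+K_i$. Abort unless $0<m_i\le1+2\varepsilon$.
3. Choose cosets $U,U'$ of $V_i$ with $U+U'=z+K_i$, with probability proportional to $|A\cap U||C\cap U'|$. Call the pair *light* if the density of $A\cap U$ is below $\varepsilon$ times that of $A$, or likewise for $C$. Abort if it is light.
4. Move to the state with subspace $V_i$ and sets $A\cap U$, $B_i$, $C\cap U'$.

The invariants are preserved, and each step makes poly queries. At a leaf of $\Pi$ we output its label.

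*Proof of Theorem 1.1.* Fix $z$. A uniform triple with sum $z$ also determines a path of states: at each step, take the piece and the cosets that contain it, and apply the same abort rules. Let $P(\sigma)$ be the probability that this path reaches the state $\sigma$. Let $Q(\sigma)$ be the probability that the simulation reaches it. Define the ideal weight
$$I(\sigma)=\frac{|A||B||C|}{4^n|V|}.$$
Regularity of the idle set gives $P(\sigma)\le(1+\varepsilon)I(\sigma)$.

**The simulation dominates.** Summing over the pairs in step 3 gives
$$\sum|A\cap U||C\cap U'|=m_i|A||C|\,|V_i|/|V|.$$
Hence the simulation moves from $\sigma$ to a child $\sigma'$ with probability exactly $I(\sigma')/(m_iI(\sigma))$. Since $m_i\le1+2\varepsilon$, every state satisfies
$$Q(\sigma)\ge(1+2\varepsilon)^{-2s}I(\sigma)\ge(1-O(s\varepsilon))P(\sigma).\tag{3}$$

**The true path rarely aborts.** We claim that it reaches $\sigma$ and aborts there with probability $O(\varepsilon)I(\sigma)$.

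The set $H=\{\varphi>1+\varepsilon\}$ has density below $2^{-D}$, since otherwise $E=H$ would violate (2). Also $\varphi\le2^d$. So for any $B_0\subseteq B$, the probability of reaching $\sigma$ with the active input in $B_0$ is
$$\frac{I(\sigma)}{|B|}\sum_{y\in B_0}\varphi(z+y)\le I(\sigma)\Big((1+\varepsilon)\frac{|B_0|}{|B|}+2^{2d-D}\Big).\tag{4}$$
Step 1 discards an $O(\varepsilon)$ fraction of $B$. For step 2, note that
$$m_i\le1+\varepsilon+2^d\,\frac{|(z+H)\cap K_i|}{|K_i|}.$$
By Lemma 3.3, the pieces with $m_i>1+2\varepsilon$ have total weight at most $3\cdot2^{d-D/4}/\varepsilon\le\varepsilon$. Pieces with $m_i=0$ never occur on the true path. By (4), the first two steps contribute $O(\varepsilon)I(\sigma)$.

For step 3, let $\alpha_A$ and $\alpha_C$ be the densities of $A$ and $C$. Fix $i$ and a pair that is light on the side of $A$, with both intersections nonempty. Enlarge $A\cap U$ to a set of density between $\varepsilon\alpha_A$ and $2\varepsilon\alpha_A$ in $U$. Enlarge $C\cap U'$ in the same way if it is also light. Both densities are now at least $2^{-d}$. Since $B_i$ is regular, the number of triples with sum $z$ that use this piece and this pair is at most
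$$(1+\varepsilon)\cdot2\varepsilon\alpha_A\,|B_i|\,\big(|C\cap U'|+2\varepsilon\alpha_C|V_i|\big).$$
There are $|V|/|V_i|$ choices of $U'$, and each determines $U$. The sum over them is $O(\varepsilon)\alpha_A|B_i||C|=O(\varepsilon)\,w_i\,4^nI(\sigma)$. Pairs that are light on the side of $C$ are handled symmetrically. Summing over $i$ proves the claim.

**Conclusion.** By (3), the ideal weights of the states after any fixed number of steps sum to $O(1)$. So the true path aborts with probability $O(s\varepsilon)$. Applying (3) to the final states shows that the two outputs are within distance $O(s\varepsilon)\le\delta$. ∎

## 4 Linearizing Multi-Pass Streaming Algorithms

In this section we prove Theorem 1.2. The parameters are now
$$\eta=\frac\delta{\kappa p},\qquad d=\lceil\kappa(ps+\log_2(1/\eta))\rceil,\qquad k=10d,\qquad P=(\kappa nd/\eta)^\kappa,\qquad N_0=2MP^{6p}.$$

Fix a kernel $\Lambda$. A random vector $S$ is an *$(r,\rho)$-mask* if there is a random pair $(\Lambda',\tilde S)$ such that:

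* $\Lambda'$ takes finitely many values, each cut out of $\Lambda$ by at most $r$ further measurements;
* $\mathrm{TV}(S,\tilde S)=O(\eta)$;
* conditioned on $\Lambda'$, we have $\mathrm{TV}(\tilde S,\tilde S+v)=O(\eta)$ for every $v\in\Lambda'$ with $|v|\le\rho$.

All radii $\rho$ used below satisfy $P\rho\le N_0$.

### 4.1 Masks from many shares

**Lemma 4.1.** *Let $D$ be an integer with $d\le D\le O(d^4/\eta^2)$, and let $R'\ge P\rho$ and $R\ge PR'$. Let $x,t_1,\dots,t_k$ be independent, where $x$ is $(R,d)$-dense and each $t_i$ is $(R',D)$-dense. Put $S=x+\sum_it_i$. There are at most $50D$ measurements whose kernel $\Lambda'$ in $\Lambda$ satisfies $\mathrm{TV}(S,S+v)\le10\eta$ for all $v\in\Lambda'$ with $|v|\le\rho$.*

*Proof.* Let $L=\lceil2k^2/\eta\rceil$ and $\beta=1/(4\pi L)$. Define
$$|\theta|_*=\sup\{\|\theta\cdot v\|_{\mathbb T}:\ v\in\Lambda,\ |v|\le\rho\}.$$
Call $\theta$ *heavy* if $|\mathbb E\,e(\theta\cdot t_i)|\ge1/2$ for at least half of the indices $i$. Call a list of frequencies *separated* if every nontrivial combination of them with coefficients in $\{-1,0,1\}$ has $|\cdot|_*>\beta$.

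**Choosing the measurements.** Suppose that some separated list has $50D$ heavy frequencies. By averaging, there are an index $i$, members $\theta_1,\dots,\theta_{25D}$ of the list, and unit complex numbers $\omega_j$ with $\mathbb E\operatorname{Re}(\omega_je(\theta_j\cdot t_i))\ge1/2$. Consider the Riesz product
$$\Phi(t)=\prod_{j\le25D}\Big(1+\tfrac14\operatorname{Re}(\omega_je(\theta_j\cdot t))\Big).$$
Jensen's inequality and the bound $\ln(1+u)\ge u-u^2$ for $|u|\le1/4$ give $\mathbb E\Phi(t_i)\ge e^{25D/16}$.

On the other hand, expand the product and apply Lemma 2.2(2) to each nonconstant term. Under the Gaussian that dominates $t_i$, the mean of $\Phi$ is at most $1+3(5/4)^{25D}e^{-\pi\beta^2P^2}\le2$. So $\mathbb E\Phi(t_i)\le2^{D+1}$, a contradiction.

Now take a maximal separated list $(\theta_j)$ of heavy frequencies. It has fewer than $50D$ members. By maximality, every heavy $\theta$ is within $\beta$, in $|\cdot|_*$, of a $\{-1,0,1\}$-combination of them. Round each $\theta_j$ to the nearest $a_j/N$ with $a_j\in\mathbb Z^n$, and use the $a_j$ as measurements. Here we take $N=\lceil N_0\rceil$ in the real case, and no rounding is needed in the modular case. For $v\in\Lambda'$ with $|v|\le\rho$, every heavy $\theta$ satisfies
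$$\|\theta\cdot v\|_{\mathbb T}\le\beta+50D\sqrt n/P\le2\beta.\tag{5}$$

**A Fourier representation.** Fix such a $v$ and a test function $h:G\to[0,1]$. Let $u$ be the density of $x$ on its coset $K$, and let $g$ be the density of $\gamma_{K,R}$. Put $T=\sum_it_i$, and fix a point $t^*$ in the support of $T$. For $y\in\Lambda$ define
$$F(y)=\int_Kh(w+y+t^*)\sqrt{g(w+y)}\cdot\frac{u(w)}{\sqrt{g(w)}}\,dw .$$
This is the correlation of two functions whose $L_2$ norms are at most $1$ and $2^{d/2}$. By Plancherel's theorem, $F(y)=\int e(\theta\cdot y)\,d\nu(\theta)$ for a complex measure $\nu$ on the characters of $\Lambda$, of total variation at most $2^{d/2}$.

For $\ell\in\{0,\dots,L\}$ we have $|\ell v+T-t^*|\le3k\sqrt nR'$. Lemma 2.2(1) then shows that $\mathbb Eh(S+\ell v)$ is within $\eta$ of
$$\mathbb EF(\ell v+T-t^*)=\int e(\ell\,\theta\cdot v)\;\mathbb E\,e(\theta\cdot(T-t^*))\,d\nu(\theta).$$

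**Polynomial approximation.** The frequencies that are not heavy contribute at most $2^{d/2-k/2}\le\eta$ to this integral. For a heavy frequency, (5) gives $e(\ell\,\theta\cdot v)=e^{i\ell\xi}$ with $|\xi|\le1/L$. Replacing this by its Taylor polynomial of degree $k$ costs at most $2^{d/2}/k!\le\eta$ in total. Taking real parts, we obtain a polynomial $q$ of degree at most $k$ with
$$|q(\ell)-\mathbb Eh(S+\ell v)|\le3\eta\qquad(\ell=0,\dots,L).$$
Let $m=\max_{[0,L]}|q'|$. Then $|q|\le3+m/2$ on $[0,L]$. Markov's inequality for polynomials gives $m\le(2k^2/L)(3+m/2)$, so $m\le4\eta$. Comparing $\ell=0$ and $\ell=1$ yields $|\mathbb Eh(S+v)-\mathbb Eh(S)|\le10\eta$. ∎

In particular, $S$ is a $(50D,\rho)$-mask, with $\tilde S=S$.

### 4.2 Masks from two shares

**Lemma 4.2.** *Let $x$ be $(P^5\rho,d)$-dense and let $x'$ be $(P^4\rho,d)$-dense and independent of $x$. Then $S=x+x'$ is an $(O(d^4/\eta^2),\rho)$-mask.*

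*Proof.* Let $\gamma$ and $\gamma'$ be the Gaussians that dominate $x$ and $x'$. Fix $h:G\to[0,1]$ and put $F(y)=\mathbb Eh(S+y)$. Let $\eta'=\eta/k$ and $\ell=\lceil\kappa d/\eta'^2\rceil$.

**Sampling.** Call a tuple $(a_1,\dots,a_\ell)$ from the support of $x'$ *good* if
$$\Pr_{w\sim\gamma}\Big[\Big|\frac1\ell\sum_ih(w+a_i)-\mathbb E_{x'}h(w+x')\Big|>\eta'\Big]\le\eta'2^{-d}.$$
By the Hoeffding and Markov inequalities, $\ell$ independent copies of $x'$ form a good tuple with probability at least $1/2$. So the good tuples have $\gamma'^{\otimes\ell}$-measure at least $2^{-d\ell-1}$.

Let $y\in\Lambda$ with $|y|\le P^4\rho$. By Lemma 2.2(1), the law of $x+y$ is at most $3\cdot2^d\gamma$. Hence every good tuple satisfies
$$\Big|\frac1\ell\sum_i\mathbb Eh(x+y+a_i)-F(y)\Big|\le4\eta'.\tag{6}$$

**Almost periods.** A sample $t\sim\gamma_{\Lambda,P^3\rho}$ has $|t|\le\sqrt nP^3\rho$ with probability at least $1/2$. For such a $t$, translating the set of good tuples by $-(t,\dots,t)$ reduces its measure by a factor of at most $\exp(\ell)$. By Fubini's theorem, there is a tuple $a$ for which
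$$X=\{t\in\Lambda:\ |t|\le\sqrt nP^3\rho,\ (a_1+t,\dots,a_\ell+t)\text{ is good}\}$$
has $\gamma_{\Lambda,P^3\rho}$-measure at least $2^{-D}$, where $D=O(d\ell)=O(d^4/\eta^2)$.

Let $t,t_0\in X$, and let $y\in\Lambda$ with $|y|\le P^4\rho/2$. Apply (6) to the tuple $a+t$ at $y$, and to the tuple $a+t_0$ at $y+t-t_0$. The two averages are identical, so $|F(y+t-t_0)-F(y)|\le8\eta'$.

Fix $t_0$, and draw $t_1,\dots,t_k$ independently from $\gamma_{\Lambda,P^3\rho}$ conditioned on $X$. By telescoping,
$$\Big|F(y)-\mathbb EF\Big(y+\sum_i(t_i-t_0)\Big)\Big|\le8\eta\qquad(y\in\Lambda,\ |y|\le P^2\rho).$$
Apply Lemma 4.1 to $x,t_1,\dots,t_k$ with radius $P^2\rho$. Its conclusion persists after adding the independent vector $x'-kt_0$. We obtain a kernel $\Lambda'$, cut out by $O(D)$ measurements, such that $|F(v)-F(0)|\le26\eta$ for all $v\in\Lambda'$ with $|v|\le P^2\rho$.

**Removing the test function.** Let $g_{\Lambda'}\sim\gamma_{\Lambda',P\rho}$ be independent of $S$. By Lemma 2.2(3), its norm exceeds $P^2\rho$ with probability at most $\eta$. So for every $h$ there is such a $\Lambda'$ with
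$$|\mathbb Eh(S+g_{\Lambda'})-\mathbb Eh(S)|\le27\eta.$$
By the Hahn–Banach theorem in $L_1$, the law of $S$ is within total variation distance $28\eta$ of a finite mixture of the laws of $S+g_{\Lambda'}$. Draw $\Lambda'$ according to the weights of this mixture, and set $\tilde S=S+g_{\Lambda'}$. The required invariance follows from Lemma 2.2(3). ∎

### 4.3 The sketch

The random stream consists of blocks $B_p,B_{p-1},\dots,B_1,B_0$, in this order. Put $\rho_j=2MP^{6(p-j)}$. For $j\ge1$, the block $B_j$ has one batch of width $P^5\rho_j$. It also has $k$ batches of width $P^4\rho_j$ in case (a), and one such batch in case (b).

A batch of width $R$ is drawn independently from $\gamma_{G,R}$, conditioned on having norm at most $\sqrt nR$. The block $B_0$ is the single batch that makes the total equal to $z$. Let $S_j$ be the sum of $B_j$, and put $y_j=z-\sum_{i>j}S_i$. Then $|y_j|\le\rho_j/2$ for $j\ge1$, and every batch has norm at most $N_0$.

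The sketch records the memory states of $\mathcal A$ between batches. It also keeps the kernel $\Lambda$ of its measurements so far,,and a coset of $\Lambda$ for each batch that it has not yet used. The *current law* of such a batch is its original law, conditioned on this coset and on producing its recorded state transitions. Initially $\Lambda=G$.

For $j=1,\dots,p$, round $j$ is as follows.

1. Simulate pass $j$ through $B_p,\dots,B_j$, drawing each outgoing state according to the current law of the batch.
2. Abort unless every batch of $B_j$ is $(R,d)$-dense over $\Lambda$, where $R$ is its width. Let $\pi_j$ be the product of their current laws. By Lemma 4.1 or 4.2, their sum is an $(r,\rho_j)$-mask. Draw the corresponding pair $(\Lambda',\tilde S)$.
3. Make the at most $r$ measurements that determine $z+\Lambda'$. For each batch of $B_p,\dots,B_{j+1}$, draw its coset of $\Lambda'$ from its current law. The coset $y_j+\Lambda'$ is now known. Let $y'$ be a shortest vector in it. Set $w_{j-1}=y'-\tilde S$, and replace $\Lambda$ by $\Lambda'$.
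4. If $j=1$, set $B_0=w_0$. Otherwise draw $B_{j-1}$ from $\pi_{j-1}$ conditioned on having sum $w_{j-1}-w_{j-2}$, and abort if this sum has density zero.
5. The blocks $B_{j-1},\dots,B_0$ are now explicit and have total $w_{j-1}$. Finish pass $j$ on them.

After round $p$, return the output of $\mathcal A$.

When $G=\mathbb R^n$, we assume that the transitions of $\mathcal A$ are Borel. The choices in step 2 can then be made measurably, by taking the first valid entry in an enumeration of the finite mixtures with rational weights.

### 4.4 Correctness

*Proof of Theorem 1.2.* Fix $z$.

**The batches stay dense.** The current law of a batch is $\gamma_{K,R}$ conditioned on some set. Let $\alpha$ be the $\gamma_{K,R}$-measure of this set. Initially $\alpha\ge1/2$.

Drawing an outgoing state selects one of at most $2^s$ parts, and a part of measure $\alpha'$ is selected with probability $\alpha'/\alpha$. Thus $\mathbb E[1/\alpha']\le2^s/\alpha$. When we draw a finer coset, its law is the Gaussian law of that coset reweighted by $\alpha'/\alpha$. In this case $\mathbb E[1/\alpha']\le1/\alpha$.

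Hence $\mathbb E[1/\alpha]\le2^{ps+1}$ throughout. In any round, step 2 aborts with probability at most $(k+1)2^{ps+1-d}\le\eta$.

**A hybrid argument.** Let $Z_0$ be the true random stream. Define $Z_j$ by running $j$ rounds and then completing the stream as follows:

* keep the explicit blocks $B_{j-1},\dots,B_0$;
* draw $B_p,\dots,B_{j+1}$ from their current laws;
* draw $B_j$ from $\pi_j$ conditioned on having sum $y_j-w_{j-1}$.

Set $Z_j=\bot$ if the sketch aborts or this last sum has density zero. If $Z_j\ne\bot$, the recorded states are exactly those of the first $j$ passes of $\mathcal A$ on $Z_j$.

We compare $Z_{j-1}$ with $Z_j$. Condition on three things: the first $j-1$ rounds, the states of pass $j$ through $B_j$, and the values of $B_p,\dots,B_{j+1}$. These have the same joint law in both experiments, because sampling a batch in stages does not change its law. Assume that step 2 does not abort.

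The vector $y_j$ is now fixed. In both experiments, the rest of the stream is generated by the same rule from the total $w$ of $B_{j-1},\dots,B_0$. Namely, $B_j$ is drawn from $\pi_j$ given its sum $y_j-w$, and $B_{j-1}$ is drawn as in step 4.

In $Z_{j-1}$ this total is $w=y_j-S$, where $S$ is the sum of a sample from $\pi_j$. In $Z_j$ it is
$$w=y_j-(\tilde S+v),\qquad v=y_j-y'\in\Lambda',\qquad|v|\le\rho_j.$$
The conditioning does not change the law of $(\Lambda',\tilde S)$, and it makes $v$ a function of $\Lambda'$. By the definition of a mask, the two laws of $w$ are within $O(\eta)$.

Therefore $\mathrm{TV}(Z_{j-1},Z_j)=O(\eta)$ and $\mathrm{TV}(Z_0,Z_p)=O(p\eta)$. The sketch returns $\mathcal A(Z_p)$ whenever $Z_p\ne\bot$, which proves the theorem. ∎

## 5 Consequences for Real Dimensionality Reduction

### 5.1 Norms

*Proof of Corollary 1.3.* Extend the algorithm to $\mathbb R^n$ by rounding each batch to a nearest integer vector. This changes the total by at most $b\sqrt n$ in Euclidean norm. Choose $M=b\,n^{O(1)}/\varepsilon$ so that this error has norm at most $\varepsilon\|z\|$ whenever $|z|\ge M/4$. Theorem 1.2(a), with $G=\mathbb R^n$ and $\delta=0.05$, gives the required sketch for $M/4\le|z|\le M$.

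For general $z$, add $O(1)$ independent random-sign measurements to the first round. They estimate $|z|$ within a factor of $2$ with probability $0.95$ [AMS99]. If the estimate is zero, output zero. Otherwise use it to choose $\lambda$ with $|\lambda z|\in[M/4,M]$, run the sketch on $\lambda z$, and divide its answer by $\lambda$. No extra round is needed, since the first-round answers can be rescaled after they arrive. ∎

### 5.2 The top singular pair

*Proof of Corollary 1.4.* Suppose that $p\le\log n$. Rounding and rescaling as above gives a real sketch that outputs unit vectors with $a^\top Zb\ge\|Z\|_{\rm op}/3$ with probability $0.8$, for every matrix $Z$. Treat $ab^\top$ as one more linear measurement, made in round $p+1$. The total number of measurements is $k=O(p^2n^{2-\beta})$.

Let $Z=W+\lambda\theta$, where $W$ has independent standard Gaussian entries, $\lambda=20\sqrt n$, and $\theta=uv^\top$ for independent uniform unit vectors $u,v$. With high probability $\|W\|_{\rm op}\le3\sqrt n$. A correct output then has $\langle ab^\top,\theta\rangle\ge1/10$.

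Let $\Pi_t$ be the orthogonal projection onto the span of the measurements in the first $t$ rounds. Define
$$\varepsilon_t=\kappa^t\max(2\sqrt k/n,\ n^{-1/4}),\qquad\mathcal E_t=\{|\Pi_t\theta|\le\varepsilon_t\}.$$
We use the subscript $0$ for the experiment $Z=W$, in which $\theta$ is independent of the measurements. In that experiment $\mathbb E_0|\Pi_t\theta|^2\le k/n^2$. Also $|\Pi_t\theta|$ is $1$-Lipschitz in each of $u$ and $v$. Concentration on the sphere gives $\Pr_0[\neg\mathcal E_t]\le2\exp(-cn\varepsilon_t^2)$ for an absolute constant $c>0$.

Given $\theta$, the likelihood ratio of the first $t$ rounds is $L_t=\exp(\lambda\langle\Pi_t\theta,Z\rangle-\lambda^2|\Pi_t\theta|^2/2)$. Its square is $\exp(\lambda^2|\Pi_t\theta|^2)$ times the likelihood ratio for $2\lambda$. Hence $\mathbb E_0[L_t^2\mathbf 1_{\mathcal E_t}]\le\exp(400n\varepsilon_t^2)$. The first $t$ rounds determine $\Pi_{t+1}$, so the Cauchy–Schwarz inequality gives
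$$\Pr[\mathcal E_t\setminus\mathcal E_{t+1}]\le\big(2\exp(400n\varepsilon_t^2-cn\varepsilon_{t+1}^2)\big)^{1/2}\le2\exp(-\sqrt n).$$
The event $\mathcal E_0$ always holds, so $\mathcal E_{p+1}$ holds with probability $1-o(1)$. Correctness forces $\varepsilon_{p+1}\ge1/10$. Since $\varepsilon_0=n^{-\Omega(1)}$, we conclude that $p=\Omega(\log n)$. ∎

## A Missing Proofs from Section 2

*Proof of Lemma 2.2.* In the modular case the distributions are uniform on cosets, and all three claims are immediate. We consider the other two cases.

For the first claim, $|\ln(g(x+v)/g(x))|\le\pi(2|x||v|+|v|^2)/R^2\le\zeta$.

For the second claim, assume $v\ne0$ and condition on the coset of $\mathbb Zv$ containing $t$. Then $t=t_0+mv$, where $m\in\mathbb Z$ has probability proportional to $\exp(-\pi(m-c)^2/\sigma_0^2)$ for some $c\in\mathbb R$ and $\sigma_0=R/|v|\ge\sigma$. Poisson summation gives
$$|\mathbb E\,e(m\,\theta\cdot v)|\le\frac{\sum_{j\in\mathbb Z}\exp(-\pi\sigma_0^2(j-\theta\cdot v)^2)}{1-2\sum_{j\ge1}\exp(-\pi\sigma_0^2j^2)}\le3\exp(-\pi\sigma^2\|\theta\cdot v\|_{\mathbb T}^2).$$

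For the third claim, the moment bound is immediate when $\Lambda$ is a real subspace. For a lattice it is [Ban93, Lemma 1.3]. Since $\mathbb Et=0$, the relative entropy between the laws of $t$ and $t+v$ is $\pi|v|^2/R^2$. Pinsker's inequality completes the proof. ∎
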